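\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Tt}{\mathcal T}
\newcommand{\blambda}{\boldsymbol{\lambda}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The $P_\lambda$ problem and bases of analytic polynomials]{The $P_\lambda$ problem for localized projections and\\ bounded orthonormal bases of analytic polynomials}
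\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the finite-dimensional $P_\lambda$ problem for projections whose kernels decay exponentially on a metric space of polynomial growth. The range of such a projection has an orthonormal basis which is equivalent to the unit vector basis of $\ell_p^N$ for all $1\le p\le\infty$ at once, with a constant that depends only on the growth and the decay. It follows that, for every $n$ and every $1\le r<\infty$, the spaces $\Pp_m(\ell_r^n)$ of $m$-homogeneous polynomials are isomorphic to $\ell_\infty^N$ uniformly in $m$. For $r=2$ this answers the question of Ryll and Wojtaszczyk in all dimensions. We also obtain a uniformly bounded orthonormal basis of homogeneous polynomials in the Hardy space of the ball of $\CC^n$, which Bourgain had constructed for $n=2,3$. The same holds for the sections of the powers of any positive line bundle, which answers a question of Shiffman.
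\end{abstract}

\maketitle

\section*{Introduction}

Must a finite-dimensional Banach space which is well complemented in every superspace be close to $\ell_\infty^N$? This is one of the oldest questions of local Banach space theory, and spaces of homogeneous polynomials have been a test case for it since the early 1980s. We give an affirmative answer for a large class of spaces, defined by a geometric condition on the projection, and use it to settle several problems on bases of polynomials. Our tools come from Banach space theory, operator $K$-theory and probabilistic combinatorics. All spaces are complex.

\smallskip
\noindent{\bf The projection constant.}
For an $N$-dimensional subspace $X$ of a space $L_\infty(\mu)$, the projection constant $\blambda(X)$ is the least norm of a projection from $L_\infty(\mu)$ onto $X$. It does not depend on the embedding, and it is at most the Banach--Mazur distance $d(X,\ell_\infty^N)$. The \emph{$P_\lambda$ problem} asks whether, conversely,
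\[
d(X,\ell_\infty^N)\le f\big(\blambda(X)\big)
\]
for some function $f$ independent of $N$; see \cite[Problem 23]{LS} for a recent account. Zippin \cite{Z} proved this for $\blambda(X)$ close to $1$, and quantitative versions of his theorem appear in \cite{Ko,Lin}. For arbitrary values of $\blambda(X)$, it is known that $X$ contains a good copy of $\ell_\infty^k$ with $k$ proportional to $N$ \cite{B82,JS}.

\smallskip
\noindent{\bf The unconditional basis constant.}
By a theorem of Lindenstrauss and Pe{\l}czy\'nski \cite{LP}, the problem amounts to asking whether $\blambda(X)$ controls the unconditional basis constant $\bchi(X)$. Defant, Galicer, Mansilla, Masty{\l}o and Muro \cite{DGMMM} compare these invariants for spaces of polynomials, among them the space $\Pp_m(X_n)$ of $m$-homogeneous polynomials on $X_n=(\CC^n,\|\cdot\|)$ with the supremum norm on the unit ball. Their comparisons hold up to factors $C^m$. If $n$ is fixed and $m\to\infty$, such a factor exceeds the dimension, and the $P_\lambda$ problem arises in just this range. Indeed, Ryll and Wojtaszczyk \cite{RW} discovered that
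\[
\blambda\big(\Pp_m(\ell_2^n)\big)\le 2^{n-1},\qquad m\in\mathbb N,
\]
and asked whether these spaces are uniformly isomorphic to spaces $\ell_\infty^N$. Bourgain \cite{B89} confirmed this for $n=2$.

\smallskip
\noindent{\bf Bounded orthonormal bases.}
A companion problem asks whether the Hardy space of the Euclidean ball of $\CC^n$ has a uniformly bounded orthonormal basis of homogeneous polynomials. Bourgain constructed one for $n=2$ \cite{B85} and, thirty years later, for $n=3$ \cite{B16}. Shiffman \cite{Sh} posed the question for the spaces $H^0(M,\mathcal L^m)$ of holomorphic sections of the powers of a positive line bundle. He found uniformly bounded orthonormal systems which span a fixed proportion of the dimension, and Marzo and Ortega-Cerd\`a \cite{MO} raised this proportion to $1-\varepsilon$, with a bound depending on $\varepsilon$.

\smallskip
\noindent{\bf Summary of key results.}
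Section 1 fixes the notation and collects the facts we quote.

Section 2 contains the main result, Theorem~\ref{main}. If an orthogonal projection of rank $N$ has a kernel which decays exponentially on a metric space of polynomial growth, then its range has an orthonormal basis $(u_j)$ with
\[
C^{-1}\|c\|_p\le\Big\|\sum_{j=1}^Nc_ju_j\Big\|_p\le C\|c\|_p,\qquad c\in\CC^N,\quad 1\le p\le\infty,
\]
where $C$ depends only on the growth and the decay. Corollary~\ref{plambda} then solves the $P_\lambda$ problem for all projections on $\ell_\infty(V)$ which are close to a band matrix over a space $V$ of polynomial growth. We do not settle the problem without this hypothesis, and our constants are not explicit.

In Section 3 we prove that
\[
\sup_m\,d\big(\Pp_m(X_n),\ell_\infty^{\dim\Pp_m(X_n)}\big)<\infty
\]
for $X_n=\ell_r^n$ with $1\le r<\infty$ (Theorem~\ref{ellr}), and for every $X_n$ with a smooth strongly pseudoconvex ball (Corollary~\ref{spc}). The problems on bounded orthonormal bases are solved in Corollary~\ref{hardy} and Theorem~\ref{bundle}.

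In general the vectors $u_j$ cannot be concentrated near single points. The obstruction, which is of Balian--Low type, is a class in $K$-theory \cite{LT}. Wilson bases \cite{DJJ} avoid it by means of a reflection symmetry, but no symmetry is available here. We show instead that the class is also represented by a direct sum of model projections of much smaller total size. The models form one fixed family, so this step can be repeated without loss, and the decomposition method combines all the steps at a bounded cost.

\section{Background and notation}

For a matrix or an integral operator $T$, we write $\|T\|$ for its norm on $L_2$, and $\|T\|_*$ for the larger of its norms on $L_1$ and $L_\infty$. Then $\|T^*\|_*=\|T\|_*$, and this number bounds the norm of $T$ on every $L_p$. Projections are orthogonal, except in Corollary~\ref{plambda}. The \emph{size} of a square matrix is its number of rows, and $I_t$ and $I_W$ are the identities of $\CC^t$ and $\ell_2(W)$.

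For projections $P$ and $Q$ we write $P\approx_CQ$ if there is $U$ with
\[
U^*U=P,\qquad UU^*=Q,\qquad \|U\|_*\le C.
\]
The constants multiply under composition. Direct sums are taken over disjoint unions, so a direct sum of any number of $C$-equivalences is a $C$-equivalence. If $P$ has size $s$, the row $U=(P,\ I_s-P)$ shows that
\begin{equation}\label{compl}
P\oplus(I_s-P)\approx_CI_s,\qquad C=1+2\|P\|_*.
\end{equation}

A finite (pseudo)metric space $(V,\rho)$ has \emph{growth $K$}, where $K\ge1$, if its closed balls satisfy
\[
|B(v,t)|\le K(1+t)^K,\qquad v\in V,\ t\ge0.
\]
A matrix $T$ on $V$ \emph{decays} if $|T(v,w)|\le Ce^{-\rho(v,w)/C}$. Sums, products and adjoints of decaying matrices decay, and $\|T\|_*$ is bounded. Here and in the next lemma, the new constants depend only on $K$ and on the given data, and not on $V$. The lemma is classical; see \cite{J}.

\begin{lemma}\label{calculus}
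Let $T$ be a decaying matrix on a space of growth $K$.
\begin{itemize}
\item[(i)] If $T^{-1}$ has norm at most $C$ on some $\ell_p(V)$, then $T^{-1}$ decays.
\item[(ii)] If $T=T^*$ has its spectrum in a compact set $\Sigma$, and $\varphi$ is holomorphic near $\Sigma$, then $\varphi(T)$ decays.
\item[(iii)] If the nonzero singular values of $T$ are at least $1/C$, then the partial isometry in the polar decomposition of $T$ decays.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $w$, and let $M$ be multiplication by $e^{\varepsilon\rho(\cdot,w)}$. The entries of $MTM^{-1}-T$ are bounded by $|T(v,v')|(e^{\varepsilon\rho(v,v')}-1)$. Hence $\|MTM^{-1}-T\|_*\le1/(2C)$ for small $\varepsilon$, and $MT^{-1}M^{-1}$ has norm at most $2C$ on $\ell_p(V)$. This gives $|T^{-1}(v,w)|\le2Ce^{-\varepsilon\rho(v,w)}$, which is (i). Cauchy's formula yields (ii), and (iii) follows by applying (ii) to $T^*T$.
\end{proof}

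To keep track of uniformity we work with families. Give $\RR^D$ the maximum norm, and fix cubes $Q_i=[0,a_i]^D$ with $a_i\ge1$, where $i$ runs through an index set. A statement holds \emph{for large cubes} if it holds whenever $a_i$ exceeds some constant.

A \emph{located set} $V=(V_i)$ is a family of finite sets with maps $x\colon V_i\to\RR^D$, such that for some $C$ independent of $i$, all points are placed within distance $C$ of $Q_i$, and each unit cube receives at most $C$ points of $V_i$. A family $T=(T_i)$ of matrices between located sets is \emph{local} if
\[
|T_i(v,w)|\le Ce^{-|x(v)-x(w)|/C}
\]
with $C$ independent of $i$. We put $\|T\|=\sup_i\|T_i\|$. Lemma~\ref{calculus} applies to local families.

For local projections we write $P\sim Q$ if $U^*U=P$ and $UU^*=Q$ for some local $U$. This implies $P_i\approx_CQ_i$ with $C$ independent of $i$. The polar decomposition of $QP$ shows that
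\begin{equation}\label{close}
\|P-Q\|<1\quad\Longrightarrow\quad P\sim Q.
\end{equation}

Besides the basic properties of $K$-theory \cite{Bl}, we use two theorems.
\begin{itemize}
\item \emph{Connes' Thom isomorphism} \cite{C}. If $\RR^D$ acts continuously on a $C^*$-algebra $A$, there is an isomorphism $K_{j+D}(A)\to K_j(A\rtimes\RR^D)$ which is natural for equivariant homomorphisms.
\item \emph{The Chern character} \cite{AH,Ka}. For a locally compact Hausdorff space $Y$, it is a natural isomorphism of $K_j(C_0(Y))\otimes\mathbb Q$ onto the sum of the \v Cech groups $H_c^k(Y;\mathbb Q)$ with $k\equiv j \pmod 2$. It respects the long exact sequences.
\end{itemize}

\section{Localized projections and the distance to $\ell_\infty^N$}

A projection $\Pi$ on $L_2(\Omega,\mu)$ is called \emph{$K$-localized} if there are a finite metric space $(V,\rho)$ of growth $K$ and a measurable partition $(\Omega_v)_{v\in V}$ of $\Omega$, such that $\mu(\Omega_v)\le K$ and $\Pi$ has a kernel with
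\[
|\Pi(x,y)|\le Ke^{-\rho(v,w)/K},\qquad x\in\Omega_v,\ y\in\Omega_w.
\]
Such a projection is a Hilbert--Schmidt operator, and so has finite rank.

\begin{theorem}\label{main}
For every $K$ there is $C$ with the following property. The range of every $K$-localized projection has an orthonormal basis $u_1,\dots,u_N$ such that
\[
C^{-1}\|c\|_p\le\Big\|\sum_{j=1}^Nc_ju_j\Big\|_{L_p(\mu)}\le C\|c\|_p,\qquad c\in\CC^N,\quad 1\le p\le\infty.
\]
\end{theorem}

In the first three subsections we treat local projections whose rank is proportional to the volume of the cube. The general case is then reduced to this one.

\subsection{Building blocks}

Given $L>\tau>0$, divide $\RR^D$ into the \emph{blocks} $L(k+[0,1)^D)$, $k\in\ZZ^D$. Let $T^\Box$ be the block diagonal part of a local family $T$. A point is \emph{deep} if its distance from all blocks other than its own is at least $\tau$, and $H$ denotes the coordinate projection onto the deep points. For any $\eta,\varepsilon>0$ we can choose first $\tau$ and then $L$ so that
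\begin{equation}\label{deep}
\|(T-T^\Box)H\|\le\eta,\qquad \rank(I-H_i)\le\varepsilon a_i^D\quad\text{for large cubes}.
\end{equation}
Indeed, the first estimate involves only entries at distance at least $\tau$ from the diagonal, and it holds for all $i$ and $L$ once $\tau$ is large. For $a_i\ge L$, at most $C(\tau+1)a_i^D/L$ points are not deep.

Each block contains boundedly many points. Choosing an orthonormal basis of the range in each block, we see that a block diagonal projection $F$ satisfies $F\sim I_W$, where $W$ is a located set with $|W_i|=\rank F_i$.

\begin{lemma}\label{summand}
Let $P$ be a local projection and $\varepsilon>0$. Then $P\sim P'\oplus I_W$, where $P'$ is a local projection and $|W_i|\ge\rank P_i-\varepsilon a_i^D$ for large cubes.
\end{lemma}

\begin{proof}
Apply \eqref{deep} to $P$ with $\eta=1/4$. Let $F\le H$ be the spectral projection of $HP^\Box H$ for $[3/4,\infty)$; it is block diagonal. The operator $HPH$ is the identity on the intersection of the ranges of $P$ and $H$. By the min--max principle, $\rank F_i\ge\rank P_i-\varepsilon a_i^D$ for large cubes. Moreover $FPF\ge F/2$, so the polar decomposition of $PF$ gives $F\sim G$ for a local projection $G\le P$. Take $P'=P-G$.
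\end{proof}

The next lemma removes most of the identity summands from a stable equivalence.

\begin{lemma}\label{cancel}
Let $P$ and $R$ be local projections with $P\oplus I_A\sim R\oplus I_B$, and let $\varepsilon>0$. Then $P\oplus I_{A'}\sim R\oplus I_{B'}$ for located sets $A',B'$ such that $|A_i'|\le\size R_i+\varepsilon a_i^D$ for large cubes.
\end{lemma}

\begin{proof}
Let $U$ implement the equivalence, and apply \eqref{deep} to $U$ with $\eta=1/10$. Let $F\le I_A$ be the projection onto the space of those $f\in\ell_2(A)$ which are supported on deep points and satisfy $U^\Box f\in\ell_2(B)$. It is block diagonal, and counting linear conditions gives
\[
\rank(I_A-F)_i\le\size R_i+\varepsilon a_i^D\quad\text{for large cubes}.
\]
The operator $S=U^\Box F$ is block diagonal, and so is its range projection $F'\le I_B$. Since $S$ is within $\eta$ of the partial isometry $UF$, both $F'$ and $UFU^*$ are within $2\eta+\eta^2$ of $SS^*$. Hence, by \eqref{close},
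\[
P\oplus(I_A-F)\sim(R\oplus I_B)-UFU^*\sim R\oplus(I_B-F').
\]
Finally, $I_A-F$ and $I_B-F'$ are block diagonal, and hence equivalent to identities.
\end{proof}

\subsection{The $K$-theory bridge}

Let $\Aa$ be the commutative $C^*$-algebra of all families $(f_i)$ of functions on $\RR^D$ which are uniformly bounded, uniformly equicontinuous, and tend to $0$ uniformly in $i$ as the distance from $Q_i$ tends to infinity. Translations act continuously on $\Aa$, and we put $\Bb=\Aa\rtimes\RR^D$.

Multiplications and translations give a representation of $\Bb$ on $\bigoplus_iL_2(\RR^D)$. It is faithful: twisting the translations by a character gives a unitarily equivalent representation, and the regular representation is the direct integral of these twists. Thus $\Bb$ is the norm closure of the families of integral operators whose kernels $k_i(x,y)$ are uniformly bounded, uniformly equicontinuous, and supported where $|x-y|+\dist(x,Q_i)$ is bounded. Neither algebra changes if the $a_i$ are altered by bounded amounts.

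Let $P$ be a local projection on $V$. For $k$ large we can assign to the points of $V_i$ distinct dyadic cubes of side $2^{-k}$, each at bounded distance from its point. Their normalized indicator functions define isometries $J_i\colon\ell_2(V_i)\to L_2(\RR^D)$, and $JPJ^*\in\Bb$, as one sees by mollifying the indicators. The class $[P]=[JPJ^*]\in K_0(\Bb)$ is independent of the choices, since $J'PJ^*\in\Bb$ for any other choice $J'$. Let $\Tt\subset K_0(\Bb)$ be the subgroup generated by the classes $[I_W]$.

\begin{lemma}\label{dictionary}
Every element of $K_0(\Bb)$ is congruent modulo $\Tt$ to the class of a local projection. If $[P]-[R]\in\Tt$, then $P\oplus I_A\sim R\oplus I_B$ for some located sets $A,B$.
\end{lemma}

\begin{proof}
Let $e_k\in\Bb$ be the projection onto the span of the indicators of the dyadic cubes of side $2^{-k}$ within distance $k$ of $Q_i$. The $e_k$ form an increasing approximate unit, so $K_0(\Bb)=\varinjlim K_0(e_k\Bb e_k)$. The unital algebra $e_k\Bb e_k$ is the closure of the local families on the set of these cubes. By Lemma~\ref{calculus}(ii), each projection in a matrix algebra over it is close to a local projection. If two local projections $P,Q$ are equivalent in such an algebra, we approximate the partial isometry by a local $S=QSP$ and obtain $P\sim Q$ from Lemma~\ref{calculus}(iii). Both claims now follow from the definition of $K_0$.
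\end{proof}

From now on $L$ is a power of $2$, and the \emph{$L$-grid} is the cubical cell structure on $\RR^D$ with vertex set $L\ZZ^D$. Let $\Aa_L^q\subset\Aa$ be the ideal of the families which vanish on all its faces of dimension less than $q$. Thus $\Aa_L^0=\Aa$ and $\Aa_L^{D+1}=0$.

\begin{lemma}\label{thom}
There is an isomorphism $\Theta\colon K_D(\Aa)\to K_0(\Bb)$ which commutes with dilations of $\RR^D$ and with pull-backs along maps of index sets. It sends the image of $K_D(\Aa_L^D)$ into $\Tt$.
\end{lemma}

\begin{proof}
We use the deformation picture of the Thom isomorphism \cite{ENN}. Let $x\in\RR^D$ act on $C([0,1],\Aa)$ as translation by $tx$ in the fibre over $t$. Evaluation at $t$ is equivariant and is an isomorphism on $K$-theory. By Connes' theorem, it also induces an isomorphism on the $K$-theory of the crossed products. The crossed product is $C_0(\RR^D)\otimes\Aa$ for $t=0$, and $\Bb$ for $t>0$. Consequently the asymptotic morphism
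\[
g\otimes f\longmapsto g\big(-\sqrt{-1}\,t\nabla\big)f,\qquad t\to0,
\]
induces an isomorphism $\Theta$ from $K_0(C_0(\RR^D)\otimes\Aa)=K_D(\Aa)$ onto $K_0(\Bb)$. The formula commutes with pull-backs, and a dilation only rescales $t$.

Suppose that $f$ vanishes in a uniform neighbourhood of the boundaries of the blocks, and that the Fourier transform of $g$ is smooth and compactly supported. Then the displayed operator is block diagonal for small $t$. Such tensors span a dense subspace of $C_0(\RR^D)\otimes\Aa_L^D$. So the classes in question come from the subalgebra of block diagonal elements of $\Bb$. Compressing by $e_k$, we represent them as differences of block diagonal local projections, whose classes lie in $\Tt$.
\end{proof}

Let $C_L^q$ be the group of all families of integer $q$-cochains of the $L$-grid which are uniformly bounded and supported within bounded distance of $Q_i$. We write $\delta$ for the coboundary. By the Arzel\`a--Ascoli theorem, restriction to the $q$-faces identifies $\Aa_L^q/\Aa_L^{q+1}$ with $C_0((0,L)^q)\otimes\mathcal D$. Here $\mathcal D$ consists of the bounded functions of $i$ and of a $q$-face which tend to $0$ uniformly away from $Q_i$. Its spectrum is totally disconnected, and therefore
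\begin{equation}\label{Eone}
K_q(\Aa_L^q/\Aa_L^{q+1})=C_L^q,\qquad K_{q+1}(\Aa_L^q/\Aa_L^{q+1})=0.
\end{equation}
Let $c_L\colon K_q(\Aa_L^q)\to C_L^q$ be induced by the quotient map. The following lemma is the part of the Atiyah--Hirzebruch spectral sequence \cite{AH} that we need.

\begin{lemma}\label{cochains}
Let $\zeta\in K_q(\Aa_L^q)$.
\begin{itemize}
\item[(i)] The cochain $c_L(\zeta)$ is a cocycle. If it lies in $\delta C_L^{q-1}$, then the image of $\zeta$ in $K_q(\Aa)$ comes from $K_q(\Aa_L^{q+1})$.
\item[(ii)] If $L'\ge L$, then $\Aa_L^q\subset\Aa_{L'}^q$, and the value of $c_{L'}(\zeta)$ on a $q$-face is the sum of the values of $c_L(\zeta)$ on the $(L'/L)^q$ faces which subdivide it.
\item[(iii)] Every cocycle in $C_L^q$ has a positive multiple in the range of $c_L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\partial\colon C_L^{q-1}\to K_q(\Aa_L^q)$ be the boundary map. Then $c_L\partial=\pm\delta$. This identity and (ii) can be checked for each $i$ separately, where they are the usual facts on the cell structure of $\RR^D$.

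By exactness $\partial c_L(\zeta)=0$, so $c_L(\zeta)$ is a cocycle. If it is a coboundary, then $c_L(\zeta-\partial w)=0$ for some $w$, and $\zeta-\partial w$ comes from $\Aa_L^{q+1}$. Since $\partial w$ vanishes in $K_q(\Aa)$, we obtain (i).

For (iii), write $\Aa_L^j=C_0(Y^j)$. The stratum $Y^j\setminus Y^{j+1}$ is the product of $\RR^j$ and a totally disconnected space, so its cohomology with compact supports is concentrated in degree $j$. Hence $H_c^{q+1}(Y^{q+2};\mathbb Q)=0$, and the restriction
\[
H_c^{q+1}(Y^{q+1};\mathbb Q)\to H_c^{q+1}(Y^{q+1}\setminus Y^{q+2};\mathbb Q)
\]
is injective. If $z\in C_L^q$ is a cocycle, the Chern character of $\partial z$ lies in the first group and restricts to $\pm\delta z=0$. Thus $\partial z$ is a torsion element, and (iii) follows by exactness.
\end{proof}

We come to the central step. It rests on rounding a primitive of a cocycle, a device familiar from quantitative topology; compare \cite{CDMW}.

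\begin{proposition}\label{reduction}
For every $D$ there is a local family $\Ee$ of projections, each of rank at least the volume of its cube, with the following property. For every local projection $P$, over any family of cubes in $\RR^D$, and every $\varepsilon>0$, there is a local projection $R$ such that
\begin{itemize}
\item[(i)] $[P]-[R]\in\Tt$;
\item[(ii)] each matrix $R_i$ is a direct sum of members of $\Ee$;
\item[(iii)] $\size R_i\le\varepsilon a_i^D$ for large cubes.
\end{itemize}
\end{proposition}

\begin{proof}
We first construct $\Ee$. Fix $q<D$ with $q\equiv D\pmod 2$. Take as index set all pairs $(k,z)$, where $k\in\mathbb N$ and $z$ is an integer $q$-cocycle of the unit grid, bounded by $D$ and supported on the interior faces of $[-1,k+1]^D$. The cube of $(k,z)$ is $[0,k]^D$. The second coordinates form a cocycle $\mathbf z\in C_1^q$. By Lemma~\ref{cochains}(iii), there are $\nu\in\mathbb N$ and $\beta\in K_D(\Aa_1^q)$ with $c_1(\beta)=\nu\mathbf z$. By Lemma~\ref{dictionary}, $\Theta\beta\equiv[E^q]$ modulo $\Tt$ for a local projection $E^q=(E^q_{k,z})$. After adding an identity summand, we have
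\[
k^D\le\rank E^q_{k,z}\le\size E^q_{k,z}\le C_0k^D.
\]
Let $\Ee$ be the union of these finitely many families. The constant $C_0$ depends only on $D$.

Now let $P$ be given. We show by induction on $q=0,\dots,D$ that
\[
[P]\equiv[R^q]+\Theta\zeta\pmod{\Tt}
\]
for some $L_q$ and some $\zeta\in K_D(\Aa_{L_q}^q)$, where $R^q$ satisfies (ii) and $\size R_i^q\le(q\varepsilon/D)a_i^D$ for large cubes. By Lemma~\ref{thom}, this holds for $q=0$ with $R^0$ empty, and the case $q=D$ proves the proposition.

Assume it for some $q<D$. If $q\not\equiv D\pmod2$, then $\zeta$ comes from the next ideal by \eqref{Eone}. The same is true if $q=0$, since a finitely supported $0$-cocycle vanishes. In the remaining case, let $b\in\mathbb N$ be a bound for $c_{L_q}(\zeta)$, let $L$ be large, and put
\[
z=c_L(\zeta),\qquad k_i=\lceil a_i/L\rceil,\qquad t=\nu bL^q.
\]
By Lemma~\ref{cochains}(ii), $z_i$ is bounded by $bL^q$ and supported on the interior faces of $L[-1,k_i+1]^D$. The cohomology of a cube relative to its boundary vanishes in degree $q<D$. Hence $z_i=\delta w_i$ for an integer cochain $w_i$ supported on interior faces. We have no bound on $w_i$, but division with remainder gives
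\[
w_i=tw_i'+w_i'',\qquad 0\le w_i''<t,\qquad z_i=tz_i'+\delta w_i'',\quad\text{where } z_i'=\delta w_i'.
\]
Thus $w''\in C_L^{q-1}$. A $q$-face has $q$ pairs of opposite facets, so $|\delta w_i''|\le qt$ and $|z_i'|\le q+1\le D$.

After rescaling, $(k_i,z_i')$ is therefore one of the indices of $E^q$. Pull $\beta$ and $E^q$ back along $i\mapsto(k_i,z_i')$, and dilate by $L$. We obtain $\beta'\in K_D(\Aa_L^q)$ and a local projection $E'$ with
\[
c_L(\beta')=\nu z',\qquad \Theta\beta'\equiv[E']\pmod{\Tt},\qquad E_i'=E^q_{k_i,z_i'}.
\]
Since $c_L(\zeta-bL^q\beta')=\delta w''$, the class $\zeta-bL^q\beta'$ comes from $\Aa_L^{q+1}$ by Lemma~\ref{cochains}(i). Let $R^{q+1}$ be the direct sum of $R^q$ and $bL^q$ copies of $E'$. For $a_i\ge L$, the size has increased by at most
\[
bL^qC_0k_i^D\le2^DbC_0L^{q-D}a_i^D.
\]
As $q<D$, this is at most $(\varepsilon/D)a_i^D$ if $L$ is large enough.
\end{proof}

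\subsection{The decomposition method}

We iterate Proposition~\ref{reduction} by a finite form of Pe{\l}czy\'nski's method. Arguments of this kind go back to \cite{BDGJN} and were also used in \cite{B89}.

\begin{theorem}\label{cubes}
Let $P$ be a local projection with $\rank P_i\ge\theta a_i^D$ for some $\theta>0$ and all $i$. Then there is $C$ such that $P_i\approx_CI_{\rank P_i}$ for all $i$.
\end{theorem}

\begin{proof}
We may assume that $\theta\le1$ and, after enlarging the index set, that $P$ contains the family $\Ee$. Put $\varepsilon=\theta/4$. By Lemma~\ref{summand}, $P\sim P'\oplus I_W$ with $|W_i|\ge3\varepsilon a_i^D$ for large cubes. Let $R$ be as in Proposition~\ref{reduction}. By Lemmas~\ref{dictionary} and~\ref{cancel},
\[
P'\oplus I_A\sim R\oplus I_B,\qquad |A_i|\le2\varepsilon a_i^D\le|W_i|\quad\text{for large cubes}.
\]
The relation $\approx_C$ does not involve the positions of the points, so we may use a part of $I_{W_i}$ in place of $I_{A_i}$. This gives a constant $C$ and integers $t_i\ge0$ with
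\begin{equation}\label{step}
P_i\approx_CR_i\oplus I_{t_i},\qquad \size R_i\le\tfrac14\rank P_i,
\end{equation}
for large cubes. The remaining $P_i$ have bounded size, and satisfy \eqref{step} with $R_i$ empty if we enlarge $C$. We also take $C\ge1+2\sup_i\|P_i\|_*$.

Fix a member $Y_0$ of the family, of rank $N$. Each $R_i$ is a direct sum of members of the family, so we can apply \eqref{step} repeatedly, to all summands at once. We obtain direct sums $Y_1,Y_2,\dots$ of members, of sizes $s_j\le4^{-j}N$, such that $Y_j\approx_CY_{j+1}\oplus I$. Here $I$ stands for identities of varying size. Note that $C$ does not depend on $j$, and that $Y_j$ is empty for large $j$. Put $Y_j^\perp=I_{s_j}-Y_j$. By \eqref{compl},
\[
Y_j^\perp\oplus Y_j\approx_CI_{s_j},\qquad Y_j\oplus Y_{j+1}^\perp\approx_{C^2}I.
\]
The identity in $Y_0\approx_CY_1\oplus I$ has size at least $3N/4\ge\sum_{j\ge2}s_j$. Consequently
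\begin{align*}
Y_0\approx_CY_1\oplus I&\approx_CY_1\oplus(Y_2^\perp\oplus Y_2)\oplus(Y_3^\perp\oplus Y_3)\oplus\dots\oplus I\\
&=(Y_1\oplus Y_2^\perp)\oplus(Y_2\oplus Y_3^\perp)\oplus\dots\oplus I\approx_{C^2}I_N.\qedhere
\end{align*}
\end{proof}

\subsection{Probabilistic estimates}

Krauthgamer and Lee \cite{KL} embedded graphs of polynomial growth into lattices of bounded dimension. We need in addition that the image lies in a cube whose volume is proportional to the number of points. The proof applies the Lov\'asz local lemma at successive scales, as in \cite{LMR}, to randomly shifted distance functions of the kind used in \cite{MPX}.

\begin{lemma}\label{fold}
For every $K$ there are $D$ and $C$ such that each nonempty metric space $V$ of growth $K$ admits a $1$-Lipschitz map
\[
x\colon V\to\big[0,2|V|^{1/D}\big]^D
\]
which sends at most $C$ points into any unit cube.
\end{lemma}

\begin{proof}
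Fix an integer $D\ge8K+4$. We say that a map $x\colon V\to\RR^D$ has density $\gamma$ at scale $s$ if each closed axis-parallel cube of side $s$ receives at most $\gamma s^D$ points.

\emph{Claim.} There are $s_0$ and $C_1$, depending only on $K$, with the following property. If $x$ has density $\gamma\le2$ at a scale $s\ge s_0$, then there is a $(1/s)$-Lipschitz map $y\colon V\to[0,s]^D$ such that $x+y$ has density $\gamma+C_1/s$ at scale $s/2$.

The lemma follows from the claim. We may assume $s_0\ge2C_1+2$. Start with $x=0$, which has density $1$ at scale $|V|^{1/D}$, and halve the scale until it is less than $s_0$. The Lipschitz constants add up to at most $1$, and so do the increments of the density. The sides add up to at most $2|V|^{1/D}$, and a unit cube finally receives at most $2s_0^D$ points.

To prove the claim, let $g_{w,k}$, for $w\in V$ and $1\le k\le D$, be independent random variables with $\mathbb P(g_{w,k}\le t)=\exp(-e^{-t})$. Put
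\[
u_k(v)=\max_{w\in B(v,2s^4)}\big(sg_{w,k}-s^{-2}\rho(v,w)\big),\qquad y_k(v)=s\dist\big(u_k(v),2\ZZ\big).
\]
The bad events of the first kind are $\{|g_{w,k}|>s\}$. Each has probability at most $2e^{-s}$. If none occurs, the maximum may be extended over all $w\in V$ without changing its value, and so $y$ is $(1/s)$-Lipschitz.

Multiplying distribution functions, we see that $u_k(v)$ is distributed as a translate of $sg_{w,k}$. Its density $h$ is unimodal and at most $1/(es)$, so $\sum_{j\in\ZZ}h(t+2j)\le\frac12+\frac1{es}$ for all $t$. Therefore the law of $y(v)$ has density at most $(1+1/s)^Ds^{-D}$ on $[0,s]^D$.

Let $Q$ be a cube of side $s/2+1$ with lower corner in $\ZZ^D$. Every cube of side $s/2$ lies in such a cube. The number $Z_Q$ of points $v$ with $x(v)+y(v)\in Q$ satisfies
\[
\mathbb EZ_Q\le(1+1/s)^Ds^{-D}\int_Q\big|\{v: x(v)\in\xi-[0,s]^D\}\big|\,d\xi\le(1+1/s)^D\gamma\,(s/2+1)^D.
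\]
The bad events of the second kind are $\{Z_Q>\mathbb EZ_Q+s^{D-1}\}$. If none occurs, then $x+y$ has the required density.

Only the points with $x(v)\in Q-[0,s]^D$ contribute to $Z_Q$, and there are at most $2^{D+1}s^D$ of them. Colour them with at most $\Delta=K(1+4s^4)^K$ colours, so that points of the same colour are more than $4s^4$ apart. Within a colour class the vectors $y(v)$ are independent. By Hoeffding's inequality and the choice of $D$, the bad event has probability at most
\[
\Delta\exp\big(-2^{-D}s^{D-2}\Delta^{-2}\big)\le e^{-s}
\]
for large $s$.

Each bad event depends on $O(s^{D+4K})$ variables. Each variable affects $O(s^{4K})$ points, and each point can contribute to $O(s^D)$ of the numbers $Z_Q$. So the dependency graph has degree polynomial in $s$, while all probabilities are at most $2e^{-s}$. Only finitely many of the events are nonempty. For large $s$, the local lemma \cite{AS} shows that with positive probability none of them occurs.
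\end{proof}

\subsection{Impact on the $P_\lambda$ problem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Pi$ be $K$-localized, of rank $N\ge1$. All constants below depend only on $K$. Write $1_v$ for multiplication by the indicator of $\Omega_v$. For $\eta>0$, let $F_v$ be the spectral projection of $1_v\Pi1_v$ for $[\eta,1]$. Then
\[
\|(1_v-F_v)\Pi1_w\|\le\min\big\{\sqrt\eta,\ K^2e^{-\rho(v,w)/K}\big\}.
\]
By Schur's test and the growth condition, we can fix $\eta=\eta(K)$ so that $F=\sum_vF_v$ satisfies $\|(I-F)\Pi\|\le1/2$.

The trace of $1_v\Pi1_v$ is the squared Hilbert--Schmidt norm of $\Pi1_v$. These traces are bounded and add up to $N$. Hence the ranks of the $F_v$ are bounded, and the set $V'=\{v:F_v\ne0\}$ has at most $N/\eta$ elements. Choose an orthonormal basis of eigenfunctions of $1_v\Pi1_v$ in the range of each $F_v$. Such an eigenfunction $\varphi$ satisfies $\|\varphi\|_1\le K^{1/2}$ and $\|\varphi\|_\infty\le K^{3/2}/\eta$. Together they define an isometry $J\colon\ell_2(W)\to L_2(\mu)$ with $JJ^*=F$ and with $\|J\|_*$ bounded.

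Apply Lemma~\ref{fold} to $V'$, and place the elements of $W$ which belong to $v$ at $x(v)$. The cube has side $a=2|V'|^{1/D}$, so $N\ge2^{-D}\eta a^D$. Since $x$ is $1$-Lipschitz, the matrix $T=J^*\Pi J$ decays with respect to these positions. Since $\Pi F\Pi\ge\frac34\Pi$, it has rank $N$ and its spectrum lies in $\{0\}\cup[3/4,1]$. By Lemma~\ref{calculus}, its range projection $P$ decays, and so does $T^{-1/2}$, defined to be $0$ on the kernel of $T$. The operator $\Pi JT^{-1/2}$ shows that $P\approx_C\Pi$.

For any sequence of $K$-localized projections, the resulting matrices $P$ form a local family to which Theorem~\ref{cubes} applies. Hence there is $C=C(K)$ such that $I_N\approx_C\Pi$ for all $K$-localized $\Pi$. Let $U$ implement this equivalence, and let $u_j$ be the images of the unit vectors. They form an orthonormal basis of the range of $\Pi$, and
\[
\|Uc\|_p\le C\|c\|_p,\qquad \|c\|_p=\|U^*Uc\|_p\le C\|Uc\|_p.\qedhere
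\]
\end{proof}

For the $P_\lambda$ problem it is enough to have a hypothesis in the norm of $\ell_\infty$.

\begin{corollary}\label{plambda}
Let $V$ be a metric space of growth $K$, and let $P$ be a projection of norm at most $\lambda$ from $\ell_\infty(V)$ onto a subspace $X$ of dimension $N\ge1$. Suppose that there is a matrix $T$ with
\[
\|P-T\colon\ell_\infty(V)\to\ell_\infty(V)\|\le\frac1{100\lambda^2},\qquad T(v,w)=0\quad\text{for }\rho(v,w)>K.
\]
Then $d(X,\ell_\infty^N)\le C(\lambda,K)$.
\end{corollary}

\begin{proof}
On the circle $|\zeta-1|=1/2$, the resolvent of $P$ has norm at most $6\lambda$ on $\ell_\infty(V)$, and so that of $T$ has norm at most $7\lambda$. The Riesz projection $P_0$ of $T$ for this circle is therefore within $1/4$ of $P$. It follows that its range $X_0$ satisfies $d(X,X_0)\le5/3$. By Lemma~\ref{calculus}(i), $P_0$ decays. The nonzero singular values of an idempotent are at least $1$, so by Lemma~\ref{calculus}(iii) the orthogonal projection onto $X_0$ decays as well. Now apply Theorem~\ref{main} with the counting measure and $p=\infty$.
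\end{proof}

\section{Applications to polynomials and holomorphic sections}

Both applications use the same partition. Let $M$ be a compact connected Riemannian manifold of real dimension $2k$. Let $V$ be a maximal $m^{-1/2}$-separated subset of $M$, with the metric $\rho=\sqrt m\dist$, and let $(\Omega_v)$ be its Voronoi partition. The cells have diameter at most $2m^{-1/2}$ and volume $O(m^{-k})$. Comparing volumes shows that $V$ has growth $K$, with $K$ independent of $m$.

\subsection{Polynomials on $\ell_r^n$}

Let $\sigma$ be the normalized surface measure on the Euclidean sphere $\mathbb S\subset\CC^n$, and put $N=\binom{m+n-1}{m}$.

\begin{theorem}\label{ellr}
Let $n\ge2$ and $1\le r<\infty$. There is $C=C(n,r)$ such that for all $m$
\[
d\big(\Pp_m(\ell_r^n),\ell_\infty^N\big)\le C.
\]
In particular, the projection constant, the unconditional basis constant and the Gordon--Lewis constant of $\Pp_m(\ell_r^n)$ are bounded in $m$.
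\end{theorem}

The range of $r$ cannot be enlarged, since $\blambda(\Pp_m(\ell_\infty^2))$ is a Lebesgue constant and grows like $\log m$.

\begin{proof}
Put $a=2/r\in(0,2]$ and $b=am$. The Mazur map $\zeta\mapsto z=(\zeta_j|\zeta_j|^{a-1})_j$ carries $\mathbb S$ onto the unit sphere of $\ell_r^n$. It embeds $\Pp_m(\ell_r^n)$ isometrically into $L_\infty(\sigma)$. The monomials are orthogonal in $L_2(\sigma)$, and for $|\alpha|=m$
\[
\int_{\mathbb S}|z^\alpha|^2\,d\sigma=\frac{(n-1)!}{\Gamma(b+n)}\prod_{j=1}^n\Gamma(a\alpha_j+1).
\]
Let $E_a(t)=\sum_{k\ge0}t^k/\Gamma(ak+1)$ be the Mittag-Leffler function, and let $z,w$ be the images of $\zeta,\xi\in\mathbb S$. The kernel of the orthogonal projection onto the polynomials is then
\[
\Pi_m(\zeta,\xi)=\frac{\Gamma(b+n)}{(n-1)!\,b^b}\int_{-\pi}^{\pi}\prod_{j=1}^nE_a\big(b^ae^{i\tau}z_j\overline{w_j}\big)\,e^{-im\tau}\,\frac{d\tau}{2\pi}.
\]
For $t\ge0$ and $|\vartheta|\le\pi$ we have
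\[
|E_a(te^{i\vartheta})|\le C\exp\big(t^{1/a}\cos(\vartheta/2)\big)\le C\exp\big(t^{1/a}(\tfrac34+\tfrac14\cos\vartheta)\big).
\]
For $a=2$ the first inequality holds because $E_2(t)=\cosh\sqrt t$. For $a<2$ it follows from the classical asymptotics \cite[\S18.1]{E}, by which the left side is $O(\exp(t^{1/a}\cos(\vartheta/a)))$ for $|\vartheta|\le a\pi/2$ and $O(1)$ otherwise.

Put $u=|\langle\zeta,\xi\rangle|$. Using $\sum_j|\zeta_j\xi_j|\le1$ and Stirling's formula, we obtain
\[
|\Pi_m(\zeta,\xi)|\le Cm^{n-\frac12}\int_{-\pi}^\pi e^{-b(1-u\cos\tau)/4}\,d\tau\le C'm^{n-1}e^{-b(1-u)/8}.
\]
The last step uses $1-u\cos\tau\ge\frac12(1-u)+\frac14(1-\cos\tau)$.

Now $1-u$ is comparable to the squared distance between the images of $\zeta$ and $\xi$ in $\mathbb{CP}^{n-1}$, and $N$ is comparable to $m^{n-1}$. Lift the Voronoi partition of $\mathbb{CP}^{n-1}$ to $\mathbb S$. With respect to the measure $\mu=N\sigma$, the projection has kernel $\Pi_m/N$, and so it is $K$-localized with $K=K(n,r)$. The case $p=\infty$ of Theorem~\ref{main} completes the proof.
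\end{proof}

\begin{corollary}\label{hardy}
For every $n$, the Hardy space $H^2$ of the Euclidean ball of $\CC^n$ has an orthonormal basis of homogeneous polynomials which is uniformly bounded on the ball.
\end{corollary}

\begin{proof}
We may assume $n\ge2$. Let $(u_j)$ be the basis of $\Pp_m(\ell_2^n)$ just obtained, which is orthonormal in $L_2(N\sigma)$. The polynomials
\begin{equation}\label{fourier}
f_k=\sum_{j=1}^Ne^{2\pi ijk/N}u_j,\qquad 1\le k\le N,
\end{equation}
are orthonormal in $L_2(\sigma)$ and satisfy $\|f_k\|_\infty\le C(n)$. Take their union over all $m\ge1$, together with the constant $1$.
\end{proof}

\subsection{Positive line bundles and general norms}

Let $M$ be a compact connected complex manifold of dimension $k$, and let $\mathcal L$ be a holomorphic line bundle on $M$ with a smooth Hermitian metric of positive curvature. The curvature defines a K\"ahler metric, whose normalized volume we denote by $\sigma$.

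\begin{theorem}\label{bundle}
There is $C$ such that, for every $m$, the space $H^0(M,\mathcal L^m)$ has an orthonormal basis $s_1,\dots,s_N$ with
\[
C^{-1}N^{\frac12-\frac1p}\|c\|_p\le\Big\|\sum_{j=1}^Nc_js_j\Big\|_{L_p(\sigma)}\le CN^{\frac12-\frac1p}\|c\|_p,\qquad c\in\CC^N,\quad1\le p\le\infty.
\]
It also has an orthonormal basis whose members have supremum norm at most $C$.
\end{theorem}

\begin{proof}
It suffices to consider large $m$. Then $N$ is comparable to $m^k$, and the Bergman kernel satisfies
\[
|\Pi_m(x,y)|\le Cm^ke^{-c\sqrt m\dist(x,y)},\qquad x,y\in M,
\]
with $c,C>0$ independent of $m$ \cite[Theorem 1]{MM}. A measurable unit section of $\mathcal L^m$ identifies sections with functions. For $\mu=N\sigma$ and the Voronoi partition, the Bergman projection is thus $K$-localized with $K$ independent of $m$. Take $s_j=\sqrt Nu_j$, where $(u_j)$ is the basis from Theorem~\ref{main}. The bounded basis is given by \eqref{fourier}.
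\end{proof}

Our last result requires no lattice structure on $X_n$.

\begin{corollary}\label{spc}
Let $X_n=(\CC^n,\|\cdot\|)$ be a Banach space whose unit ball is strongly pseudoconvex with $C^\infty$ boundary. Then
\[
\sup_m\,d\big(\Pp_m(X_n),\ell_\infty^{\dim\Pp_m(X_n)}\big)<\infty.
\]
\end{corollary}

\begin{proof}
The $m$-homogeneous polynomials are the holomorphic sections of $\mathcal O(m)$ over $\mathbb{CP}^{n-1}$. The formula $|P(z)|/\|z\|^m$ defines the $m$th power of a smooth Hermitian metric on $\mathcal O(1)$, and strong pseudoconvexity says that this metric has positive curvature. Apply Theorem~\ref{bundle} with $p=\infty$.
\end{proof}

\end{document}
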